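\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\def\lr#1{\langle#1\rangle}
\def\wt#1{\widetilde{#1}}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Int}{Int}

\begin{document}

\title{The realization problem for exact Lagrangian cobordisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

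\begin{abstract}
We determine which smooth cobordisms are realized by exact Lagrangian cobordisms with a prescribed negative end $L$ of dimension at least six, when $L$ contains a $2$-sphere with nonzero $w_2$ that is contractible in the ambient manifold. Under a condition on $\pi_1$ and $\pi_2$ of the ends, it is enough to have the tangential data and the vanishing of the relative homology and of the Whitehead torsion over $\F_2[\pi_1]$. For graded Lagrangians these conditions are also necessary. As a corollary, we identify the Whitehead torsions of the exact Lagrangian $h$-cobordisms on such an $L$. We also show that an exact cobordism containing no such sphere is a homology cobordism over $\Z[\pi_1]$. Both results come from the holonomy of the orientation bundle of a loop of real Cauchy-Riemann operators, which we convert into a Whitney trick for intersection points of equal sign.
\end{abstract}

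\maketitle
\tableofcontents

\section{Introduction}

Lagrangian cobordisms were introduced by Arnold \cite{Arn}. The immersed ones obey an $h$-principle, and their study reduces to algebraic topology \cite{Eli,Aud}. Embedded exact cobordisms are constrained by Floer theory. This raises a realization problem: given an exact Lagrangian $L$, which smooth cobordisms starting at $L$ are carried by embedded exact Lagrangian cobordisms? The present work is concerned with this problem.

Several obstructions are known. Biran and Cornea \cite[Theorem 2.2.2]{BC} showed that an exact cobordism has no mod~2 homology relative to either end. They conjectured that it is Hamiltonian isotopic to the suspension of a Hamiltonian isotopy; see \cite{Sua}. Barraud and Su\'arez \cite{BS} showed that both ends surject on its fundamental group. Su\'arez \cite{Sua} proved that a \emph{spin} exact cobordism of dimension at least six is diffeomorphic to a product if its Maslov class vanishes and both ends induce isomorphisms on $\pi_1$. The spin structure serves to define signs, and without it her argument gives information only modulo~2. In the direction of existence, Haug \cite{Hau} built cobordisms by attaching Lagrangian handles, but his embedded examples are not exact.

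In this paper, we prove a converse to the mod~2 obstructions; see Theorem~\ref{main_thm}. It applies when the signs of Floer theory cannot be defined. We also show that the integral homology obstruction holds in all remaining cases; see Theorem~\ref{rigid_thm}. Together these give a classification, stated in Corollary~\ref{class_cor}, and a sharp dichotomy, stated in Corollary~\ref{dich_cor}.

Let $(M,\omega)$ be a symplectic manifold of dimension $2n$ without boundary and $(t,p_t)$ be the coordinates on $T^*\R$. A \textsf{Lagrangian cobordism} from $L$ to $L'$ is an embedded Lagrangian $V\subset M\times T^*\R$ which, outside a compact set, is the union of $L\times(-\infty,t_-]$ and $L'\times[t_+,\infty)$. Here $L,L'\subset M$ are closed connected Lagrangians. We identify $V$ with the compact cobordism obtained by cutting off its ends.

Let $(W;L,L')$ be a compact connected smooth cobordism, with only $L$ embedded in $M$. A \textsf{formal structure} on $W$ is an extension $W\to M$ of the inclusion of $L$, covered by a fiberwise complex isomorphism
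$$F\colon TW\otimes\C\longrightarrow TM\oplus\C$$
that agrees over $L$ with the one given by $L\times\R\subset M\times T^*\R$. A Lagrangian cobordism with negative end $L$ \textsf{realizes} $(W,F)$ if it is diffeomorphic to $W$ relative to $L$ and its formal structure is homotopic to $F$. Put $\pi=\pi_1(W)$. If $H_*(W,L;\F_2[\pi])=0$, the cellular chain complex of the universal cover has a torsion
$$\tau_2(W,L)\in K_1(\F_2[\pi])/\pi;$$
see \cite{Mil2}. For an $h$-cobordism, this is the reduction of the Whitehead torsion.

If a manifold $P$ is mapped to $M$, a \textsf{reversing sphere} in $P$ is a class $\sigma\in\pi_2(P)$ which vanishes in $\pi_2(M)$ and satisfies $\lr{w_2(P),\sigma}\neq0$.

\begin{thm}\label{main_thm}
Let $n\geq6$ and $L\subset M$ be a closed connected Lagrangian containing a reversing sphere. Let $(W;L,L')$ be a cobordism with $L'$ connected and with a formal structure $F$. Suppose that
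\begin{enumerate}
\item $\pi_1(L)\to\pi$ is onto, $\pi_1(L')\to\pi$ is an isomorphism, and $\pi_2(L')$ and $\pi_2(W)$ have the same image in $\pi_2(M)$;
\item $H_*(W,L;\F_2[\pi])=0$ and $\tau_2(W,L)=0$.
\end{enumerate}
Then $(W,F)$ is realized by a Lagrangian cobordism with negative end $L$. If $M$ and $L$ are exact, so is this cobordism.
\end{thm}

\begin{thm}\label{rigid_thm}
Let $M$ be a Liouville manifold and $V$ be a connected exact Lagrangian cobordism from $L$ to $L'$, with $\pi=\pi_1(V)$. If $V$ contains no reversing sphere, then $H_*(V,L;\Z[\pi])=0$.
\end{thm}

The name ``reversing'' comes from the formula of Georgieva \cite[Theorem 1.1]{Geo}. For a loop $D$ of real Cauchy-Riemann operators on the disk with boundary condition $\mathcal{F}\to\partial D^2\times S^1$, it reads
\begin{equation}\label{hol_eq}
\lr{w_1(\det D),S^1}=\big(\lr{w_1(\mathcal F),\partial D^2}+1\big)\lr{w_1(\mathcal F),1\times S^1}+\lr{w_2(\mathcal F),\partial D^2\times S^1}.
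\end{equation}
See \cite[Proposition 8.1.7]{FOOO} for the basic non-orientable example. By \eqref{hol_eq}, a disk whose boundary is dragged once over a reversing sphere comes back with the opposite sign. Theorem~\ref{rigid_thm} holds because this is the only ambiguity in the signs of Floer trajectories. Theorem~\ref{main_thm} holds because the ambiguity can be realized by an isotopy. We reverse the sign of a gradient line by rotating a quadratic form along it. This creates a framing obstruction on a Whitney disk, which a reversing sphere then removes.

\begin{cor}\label{class_cor}
Let $M$ be a Liouville manifold with $2c_1(M)=0$ and $n\geq6$. Let $L\subset M$ be a closed connected exact Lagrangian with vanishing Maslov class that contains a reversing sphere. Suppose both ends of $(W;L,L')$ are connected and induce isomorphisms on $\pi_1$, and either $\pi_2(M)=0$ or $\pi_2(L')\to\pi_2(W)$ is onto. Then $W$ is realized by an exact Lagrangian cobordism with negative end $L$ if and only if it admits a formal structure and
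$$H_*(W,L;\F_2[\pi])=0,\qquad \tau_2(W,L)=0.$$
In particular, an $h$-cobordism on $L$ is realized if and only if its Whitehead torsion lies in the kernel of $\Wh(\pi)\to K_1(\F_2[\pi])/\pi$.
\end{cor}

If $\pi$ is finite, this kernel has finite index. For $\pi=\Z/5$, for example, infinitely many nontrivial $h$-cobordisms on $L$ are exact Lagrangian cobordisms.

\begin{cor}\label{dich_cor}
Let $L$ be a closed simply connected exact Lagrangian of dimension $n\geq6$ in a Liouville manifold.
\begin{enumerate}
\item If $L$ contains no reversing sphere, every exact Lagrangian cobordism from $L$ to a simply connected Lagrangian is diffeomorphic to $L\times\R$.
\item Otherwise, for every finite abelian group $G$ of odd order, there is an exact Lagrangian cobordism from $L$ to a simply connected $L'$ with $H_2(L';\Z)\cong H_2(L;\Z)\oplus G$.
\end{enumerate}
\end{cor}

\begin{remark}
Reversing spheres are easy to arrange. Let $Q$ be a closed manifold of dimension $n\geq6$ and $S\subset Q$ be an embedded $2$-sphere with $\lr{w_2(Q),S}\neq0$. A unit conormal field lifts $S$ to an isotropic sphere in the unit cotangent bundle. Its symplectic normal bundle is the complexification of a real bundle over $S^2$ and so is trivial. Attaching a Weinstein $3$-handle \cite{Wei} gives a Liouville manifold $M$ with $2c_1(M)=0$. In it, $Q$ is exact with vanishing Maslov class and $S$ is reversing. By Corollary~\ref{dich_cor}, the theorem that nearby Lagrangians are simple homotopy equivalent to the base \cite{AK} does not survive this one subcritical handle attachment.
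\end{remark}

\begin{remark}
We do not treat dimensions $n\leq5$ or cobordisms violating condition (1) of Theorem~\ref{main_thm}. We make no claim about Hamiltonian isotopy classes. The necessity of the mod~2 conditions in Corollary~\ref{class_cor} is not new; it is taken from \cite{BC,Sua,Sul}.
\end{remark}

Several of our tools have precedents. The immersed handle attachments in Section~\ref{block_sec} are of the type used in \cite{DR,Hau}. Functions that are constant on an invariant set of a flow go back to Conley \cite{Con}. Families of quadratic forms with non-orientable negative bundle underlie the twisted generating functions of \cite{ACGK}. A different Lagrangian Whitney trick, which requires a loose concave end, appears in \cite{EMu}. Integral Floer complexes for Lagrangians that are not relatively pin were constructed by Rezchikov \cite{Rez}, and the proof of Theorem~\ref{rigid_thm} is close in spirit to his.

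Section~\ref{prelim_sec} fixes notation and describes a local model for the double points we cancel. In Section~\ref{block_sec}, we deduce Theorem~\ref{main_thm} from a cancellation result, which is proved in Section~\ref{cancel_sec}. Theorem~\ref{rigid_thm} and the two corollaries are proved in Section~\ref{ls_sec}.

\section{Conventions and preliminaries}\label{prelim_sec}

Until Section~\ref{ls_sec}, we assume $n\geq6$. A regular homotopy $\iota_t\colon\Lambda\to M$ of Lagrangian immersions is \textsf{exact} if there are functions $H_t$ on $\Lambda$ for which the \textsf{suspension}
$$(m,t)\longmapsto\big(\iota_t(m),t,H_t(m)\big)\in M\times T^*\R$$
is Lagrangian. We call $H_t$ the \textsf{generating function}. If $\iota_t$ is induced by a Hamiltonian isotopy of $M$, we take $H_t$ to be pulled back from $M$. All homotopies are reparametrized to be stationary to infinite order at their endpoints.

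We use the Gromov-Lees theorem \cite{Lee,Gro,EM} in the following form. A formal Lagrangian immersion of an $n$-manifold $P$ is a map $P\to M$ covered by a complex isomorphism $TP\otimes\C\to TM$. Suppose it is induced by a Lagrangian immersion near a closed subcomplex $P_0$, and $\omega$ pulls back to zero in $H^2(P,P_0;\R)$. Then it is homotopic relative to $P_0$ to a Lagrangian immersion. Two Lagrangian immersions that agree near $P_0$ and are formally homotopic relative to $P_0$ are homotopic relative to $P_0$ through Lagrangian immersions.

A local Hamiltonian flow applied to one sheet of a Lagrangian immersion can move a point in any direction. Thus, the usual general position arguments apply to subcomplexes of Lagrangian immersions and of their homotopies.

Fix $k$ with $2\leq k\leq n-2$ and put $l=n-1-k$.

\begin{definition}
A \textsf{diagram} is an $(n-1)$-manifold $N$ without boundary, together with
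\begin{itemize}
\item transverse submanifolds $A=A_1\sqcup\dots\sqcup A_r$ and $B=B_1\sqcup\dots\sqcup B_r$, with tubular coordinates $(\theta,y_+)\in S^k\times\R^l$ near each $A_i\cong S^k$ and $(y_-,\theta)\in\R^k\times S^l$ near each $B_j\cong S^l$;
\item smooth functions $h_A,h_B\geq0$ with zero sets $A$ and $B$, which equal $c|y_+|^2$ and $c|y_-|^2$ near these sets for some $c>0$.
\end{itemize}
A \textsf{pairing} selects one point of each $A_i\cap B_i$ and divides the other points of $A\cap B$ into pairs, each contained in a single $A_i\cap B_j$. If $l=1$, we require paired points to be adjacent on the circle $B_j$.
\end{definition}

A diagram determines an $n$-manifold $X=X(N)$. Let $x$ be the second coordinate on $N\times\R$ and $\eps_0>0$ be small. For each $A_i$, glue in the \textsf{upper handle} $\{(u,v)\in\R^{k+1}\times\R^l:|u||v|<\eps_0\}$ by $(u,v)=(e^{-x}\theta,e^xy_+)$. For each $B_j$, glue in the \textsf{lower handle} $\{(u,v)\in\R^k\times\R^{l+1}:|u||v|<\eps_0\}$ by $(u,v)=(e^{-x}y_-,e^x\theta)$.

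The field $\partial_x$ extends to a vector field $Y$ which equals $(-u,v)$ on the handles. Its zeros are the origins $a_i$ of the upper handles and $b_j$ of the lower handles. It is gradient-like for a Morse function $\varphi\colon X\to\R$ with critical points $b_j$ of index $k$ and $a_i$ of index $k+1$. We take the critical values in $(1,2)$ and take $\varphi$ unbounded on every half-trajectory that does not converge. The closure of the union of the connecting trajectories is the graph
$$\Theta=\{a_1,\dots,a_r,b_1,\dots,b_r\}\cup\big((A\cap B)\times\R\big).$$
Two paired points give two edges with the same ends. We call the resulting loop a \textsf{bigon}.

If $K\subset N$ is a compact neighborhood of $A\cup B$, let $X_K$ be the closure of $K\times\R$ in $X$. A function on $N$ that is constant near $A\cup B$ extends to a $Y$-invariant function on $X$, which we denote by the same letter.

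Fix a smooth $\rho\colon\R\to(0,\infty)$ with $\rho'>0$ such that $\rho(x)=e^{2x}$ for $x\geq-1$ and $\rho(x)=e^{-x^2}$ for $x\leq-3$. Define
\begin{equation}\label{f_eq}
f(z,x)=\rho(x)h_A(z)-\rho(-x)h_B(z),\qquad (z,x)\in N\times\R.
\end{equation}

\begin{lem}\label{f_lm}
The function $f$ extends smoothly to $X$ and has the following properties.
\begin{enumerate}
\item $f$ and $df$ vanish on $\Theta$, and $Yf>0$ on $X-\Theta$.
\item Near the part $|x|\leq1$ of an edge, $x$ and $\eta=(\eta_-,\eta_+)=(e^{-x}y_-,e^xy_+)$ are coordinates, and $f=Q(\eta)\equiv c(|\eta_+|^2-|\eta_-|^2)$.
\item $f$ is proper on each $X_K$, and $f^{-1}(0)-\Theta$ is the graph of a smooth function on $N-(A\cup B)$.
\end{enumerate}
\end{lem}

\begin{proof}
Near the disk $\{u=0\}$ of an upper handle, the first term of \eqref{f_eq} is $c|v|^2$. The second is $\exp(-\log^2|u|)$ times a function whose derivatives grow at most like powers of $1/|u|$. Hence it extends smoothly by zero. The lower handles are symmetric.

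We have $Yf=\rho'(x)h_A+\rho'(-x)h_B$ on $N\times\R$, and $Yf=2c|v|^2$ or $2c|u|^2$ on the added disks. Both terms of \eqref{f_eq} are nonnegative and vanish on $\Theta$, so their differentials vanish there. This gives (1). Claim (2) follows from the transversality of $A$ and $B$.

If $z_m\in K$, $x_m\to\infty$, and $f(z_m,x_m)$ is bounded, then $e^{2x_m}h_A(z_m)$ is bounded. A subsequence thus lies in an upper handle with $u\to0$ and $v$ bounded. The case $x_m\to-\infty$ is symmetric. Finally, $f$ increases from $-\infty$ to $\infty$ along the trajectory of $z\notin A\cup B$, and it has no zeros outside $\Theta$ on the other trajectories.
\end{proof}

Orientations of the spheres $A_i$ and the coordinates $y_-$ assign signs to the points of $A\cap B$. A thin neighborhood $P$ of $A\cup B$ is a plumbing of the tubes around $A$ and $B$, glued along boxes with coordinates $(y_-,y_+)$. To \textsf{twist} at some of the points of $A\cap B$, we reglue the corresponding boxes by the map that negates the first coordinates of both $y_-$ and $y_+$. This map preserves $h_A$, $h_B$, and the orientation of the box. We obtain a diagram $\wt P$ in which exactly the chosen signs are reversed. It has the same graph $\Theta$, and we denote its function \eqref{f_eq} by $\wt f$.

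Let $R_x$ be the rotation in the plane of the first coordinates of $\eta_-$ and $\eta_+$ by an angle that equals $0$ near $x=-1$ and $180^\circ$ near $x=1$.

\begin{lem}\label{T_lm}
There is a diffeomorphism $T$ from a neighborhood of $\Theta$ in $X(\wt P)$ to a neighborhood of $\Theta$ in $X(N)$ which is the identity on $\Theta$. The function $\wt f\circ T^{-1}$ equals $Q(R_x^{-1}\eta)$ near the parts $|x|\leq1$ of the twisted edges and equals $f$ elsewhere.
\end{lem}

\begin{proof}
Near $\Theta$, the part $x\geq1$ lies in the upper handles and the part $x\leq-1$ in the lower handles. Twisting changes neither these handles nor the function on them. Let $T$ be the identity in the handle coordinates there and along the untwisted edges. Along a twisted edge, use the coordinates $\eta$ coming from the tube around $B$ and set $T(x,\eta)=(x,R_x\eta)$. Since $R_1$ is the regluing map, the definitions match.
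\end{proof}

\begin{definition}\label{model_dfn}
A Lagrangian immersion $\iota\colon\Lambda\to M$ is \textsf{modeled on} a diagram $N$ if there are open embeddings $j_0,j_1$ of a neighborhood of $\Theta\subset X$ into $\Lambda$, with disjoint images, and a symplectic embedding $\Phi$ of a neighborhood of $\Theta\subset T^*X$ into $M$ such that
\begin{equation}\label{sheet_eq}
\iota\circ j_0=\Phi|_X,\qquad \iota\circ j_1=\Phi\circ df
\end{equation}
near $\Theta$. We also require that the only pairs of distinct points identified by $\iota$ be $\{j_0(w),j_1(w)\}$ with $w\in\Theta$.
\end{definition}

\section{Cobordisms from handle decompositions}\label{block_sec}

We first deduce Theorem~\ref{main_thm} from Proposition~\ref{block_prop}, which treats cobordisms with handles of two adjacent indices. We then construct such a cobordism as an immersion whose positive end is modeled on a diagram. Its double points are removed by Proposition~\ref{whitney_prop}, whose proof occupies the next section.

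A \textsf{block} of index $k$ is a cobordism obtained from $L\times[0,1]$ by attaching $r$ handles of index $k$ and then $r$ handles of index $k+1$. It comes with a pairing of the transverse intersection points of the attaching spheres of the latter with the belt spheres of the former; no adjacency condition is imposed. Bigons are defined as before.

\begin{prop}\label{block_prop}
Let $L\subset M$ be a closed connected Lagrangian and $(W;L,\Lambda)$ be a block of index $2\leq k\leq n-2$ with a formal structure $F$. Suppose that $\pi_1(\Lambda)\to\pi_1(W)$ is an isomorphism, every bigon is contractible in $W$, the groups $\pi_2(\Lambda)$ and $\pi_2(W)$ have the same image in $\pi_2(M)$, and $\Lambda$ contains a reversing sphere. Then $(W,F)$ is realized by a Lagrangian cobordism with negative end $L$.
\end{prop}

\begin{prop}\label{whitney_prop}
Let $\Lambda$ be closed and connected and $\iota\colon\Lambda\to M$ be a Lagrangian immersion modeled on a diagram with a pairing. Suppose that
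\begin{enumerate}
\item[(a)] $\Lambda$ contains a reversing sphere;
\item[(b)] for every bigon $\gamma$, the loops $j_0\gamma$ and $j_1\gamma$ bound disks in $\Lambda$ whose images in $M$ are homotopic relative to their common boundary.
\end{enumerate}
Then there is an exact regular homotopy $\iota_t$ from $\iota$ to an embedding with the following property. There are disjoint compact sets $\Lambda_0\supset j_0(\Theta)$ and $\Lambda_1\supset j_1(\Theta)$ such that every double point of every $\iota_t$ consists of a point of $\Lambda_0$ and a point of $\Lambda_1$ at which $H_t$ takes the same value.
\end{prop}

\begin{proof}[{\bf\emph{Proof of Theorem \ref{main_thm}}}]
The pairs $(W,L)$ and $(W,L')$ are $1$-connected and $\dim W\geq7$. By handle trading \cite{Wal}, $W$ has a decomposition on $L$ with handles of indices $2,\dots,n-1$ only. Let $(C_*,\partial)$ be its chain complex over $\F_2[\pi]$. Every elementary change of basis in $C_*$ is realized by handle slides. We divide the handles into types $a$ and $b$ so that $\partial$ takes those of type $a$ and index $k+1$ bijectively to those of type $b$ and index $k$.

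Declare all $2$-handles to be of type $b$. Suppose the $k$-handles have been divided, with $k\leq n-3$, so that those of type $b$ span the cycles in $C_k$. Each of them is $\partial c$ for some $c\in C_{k+1}$. For each, create a canceling pair of indices $k+1$ and $k+2$, and slide the new $(k+1)$-handle over $c$. These new handles are of type $a$. Slide the other $(k+1)$-handles over them until they become cycles, and declare them to be of type $b$.

At the last step, $\partial$ is an isomorphism from $C_{n-1}$ to the span of the $(n-2)$-handles of type $b$, and its class is $\pm\tau_2(W,L)=0$. After adding canceling pairs, sliding $(n-1)$-handles, and changing their lifts to the universal cover, its matrix becomes the identity.

Among the handles of each index, attach those of type $a$ first. This cuts $W$ into pieces $W_2,\dots,W_{n-2}$, where $W_k$ consists of the $k$-handles of type $b$ and the $(k+1)$-handles of type $a$. Each intersection point of an attaching sphere and a belt sphere in $W_k$ carries a label in $\pi$. Since the matrix of $\partial$ is the identity modulo $2$, there is a pairing in which paired points have equal labels. Its bigons are contractible in $W$.

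Up to homotopy, $W$ is obtained from $W_k$ by attaching cells of dimension at least $3$. Hence $\pi_1(W_k)=\pi$. If $k\leq n-3$, the same holds for the top boundary $\Lambda$ of $W_k$. In this case, $\pi_1(\Lambda)=\pi$ and $\pi_2(\Lambda)\to\pi_2(W)$ is onto, so $W_k$ satisfies the topological assumptions of Proposition~\ref{block_prop}.

If $k=n-2$, then $\Lambda=L'$ and it remains to find a reversing sphere in $L'$. By the Hurewicz theorem and Poincar\'e duality,
$$\pi_2(W,L')\otimes\F_2\cong H_2(W,L';\F_2[\pi])=0.$$
A reversing sphere in $L$ can thus be written in $\pi_2(W)$ as $\sigma'+2\beta$ with $\sigma'\in\pi_2(L')$. Choose $\beta'\in\pi_2(L')$ with the same image in $\pi_2(M)$ as $\beta$. Then $\sigma'+2\beta'$ is reversing.

We now realize the blocks in turn. After realizing one, homotope $F$ so that it agrees there with the formal structure of the Lagrangian cobordism. This gives the next block a formal structure relative to an embedded Lagrangian. Concatenating the cobordisms realizes $(W,F)$. The last claim holds because $H^1(W;\R)\to H^1(L;\R)$ is injective.
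\end{proof}

\begin{lem}\label{desusp_lm}
For every block $W$ of index $2\leq k\leq n-2$, there are a diagram $N$ with a pairing and an identification of an open subset of $L$ with
$$\{(q,\xi)\in X\times\R:\varphi(q)+\xi^2=0\}$$
such that $W$ is obtained from $L\times[0,1]$ by attaching the handles of the Morse function $\varphi+\xi^2$. The pairing is that of the block.
\end{lem}

\begin{proof}
Each $k$-handle meets the middle level of $W$ in $D^k\times S^{l+1}$. Let $\xi$ be the last coordinate of its cocore. Isotope the attaching spheres of the $(k+1)$-handles so that they meet this set in disks $D^k\times\{\theta\}$ with $\theta$ on the equator $\xi=0$. Since $l+1\geq2$, we can place the points $\theta$ in any order. If $l=1$, we make paired points adjacent.

Along each such disk, the framing of the attaching sphere can be deformed to any constant frame of $T_\theta S^{l+1}$ with the same orientation. We can thus assume that the last normal coordinate of the attaching sphere agrees with $\xi$ there, and we denote it by $\xi$ as well.

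The hypersurfaces $\xi=0$ in the attaching regions now meet $L$ in a two-sided open hypersurface $N_0$. Every handle of $W$ is the product of the $\xi$-interval with a handle of the same index attached to $N_0\times[0,1]$. Let $N$ be the middle level of this $n$-dimensional cobordism, with its attaching spheres $A_i$ and belt spheres $B_j$ and any choice of $h_A,h_B$. The interior of the cobordism is $X(N)$, with $N_0=\varphi^{-1}(0)$.
\end{proof}

Fix a compact neighborhood $K$ of $A\cup B$ in $N$.

\begin{lem}\label{g_lm}
For small $\delta>0$, there is a function $g$ on $X$, depending smoothly on $\delta$, such that
\begin{enumerate}
\item $g\leq\varphi$, and $Yg>0$ on $X-\Theta$;
\item near $\Theta$, $g<0$ and $(-g)^{3/2}=\delta^{3/2}-\frac34\eps f$ for some $\eps>0$;
\item $g-\varphi$ is supported in $X_K\cap\varphi^{-1}[-2\delta,4]$, and on this set $g\geq-2\delta$ and $|dg|$ is bounded independently of $\delta$.
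\end{enumerate}
\end{lem}

\begin{proof}
Choose $\mu\colon\R\to\R$ with $\mu(s)=s$ outside $(-2\delta,4)$ and $\mu(s)<s$ inside. We require $\mu=-\delta$ on $[0,3]$, $\mu'>0$ elsewhere, and $\mu'$ bounded independently of $\delta$. Let $\beta\geq0$ be supported in $(-2\delta,4)$ and equal $1$ near $[0,3]$. Let $\chi\colon N\to[0,1]$ be supported in $K$ and equal $1$ near $A\cup B$. Put
$$g=(1-\chi)\varphi+\chi\big(\mu(\varphi)+\beta(\varphi)\kappa(\eps f)\big),\qquad \kappa(s)=\delta-\big(\delta^{3/2}-\tfrac34s\big)^{2/3}.$$
We have $Y\chi=0$, $\kappa(0)=0$, and $\kappa'>0$. The only term of $Yg$ that can be negative involves $\beta'(\varphi)$. It is supported in a compact set on which $\mu'(\varphi)Y\varphi>0$. All claims thus hold once $\eps$ is small enough in terms of $\delta$.
\end{proof}

\begin{proof}[{\bf\emph{Proof of Proposition \ref{block_prop}}}]
\emph{The model.} Let $\vartheta(t)$ equal $0$ for $t\leq0$ and $1$ for $t\geq1$, with $\vartheta'>0$ in between. Put $g_t=\varphi+\vartheta(t)(g-\varphi)$ and consider
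\begin{equation}\label{V_eq}
\cV=\{(q,\xi,t):g_t(q)+\xi^2=0\}\longrightarrow T^*X\times T^*\R,\qquad (q,\xi,t)\longmapsto(q,\xi\,dg_t,t,\xi\,\partial_tg_t).
\end{equation}
This is the Lagrangian defined by the generating family $\xi^3/3+\xi g_t(q)$. It is immersed if $0$ is a regular value of $(q,t)\mapsto g_t(q)$. Its double points lie over the critical points of this function with negative value.

For $t<1$, the function $g_t$ increases along $Y$ away from the points $a_i$ and $b_j$. At these points, either $g_t>0$ or $\partial_tg_t<0$. For $t\geq1$, the critical set of $g_t$ is $\Theta$, where $g_t=-\delta$. Hence \eqref{V_eq} is an immersion, with double points exactly over $\Theta\times[1,\infty)$.

For $t\leq0$, the slice of $\cV$ is the open subset of $L$ in Lemma~\ref{desusp_lm}. Denote its image in $T^*X$ by $L_\varphi$. The slices do not depend on $t$ outside a compact subset of $X$, so we can extend the manifold $\cV$ by the rest of $L\times\R$. The function $t$ on the result has a nondegenerate critical point whenever some $a_i$ or $b_j$ crosses the level $g_t=0$, and no others. The field $Y+\xi\partial_\xi$ is gradient-like for all $g_t+\xi^2$ with $t<1$. Thus, the handles are those of $\varphi+\xi^2$, and the part $0\leq t\leq1$ is $W$.

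Let $C\subset X$ be the union of the descending disks of all $a_i$ and $b_j$ in $\{\varphi\geq0\}$. It lifts to the locus $\xi=0$ in $\cV$, and $W$ deformation retracts to $L\cup C$. Along $C$, the differential of \eqref{V_eq} gives an isomorphism
\begin{equation}\label{formal_eq}
TW\otimes\C\cong(TX\otimes\C)\oplus\C,
\end{equation}
whose homotopy class does not depend on $\delta$.

\emph{The chart.} By the Weinstein neighborhood theorem, there is a symplectic embedding $\Psi$ of a neighborhood of $N_0\subset T^*X$ into $M$ which takes $L_\varphi$ to $L$. It restricts to a Lagrangian embedding $e$ of a collar $|\varphi|\leq c_0$ of a large compact part of $N_0$ in $X$. This collar meets $L$ only in $N_0$.

Composing $F$ with the inverse of \eqref{formal_eq} extends $de\oplus\mathrm{id}$ over $C$ to an isomorphism $(TX\otimes\C)\oplus\C\to TM\oplus\C$. Since $U(n+1)/U(n)=S^{2n+1}$, this is homotopic, relative to the collar, to the stabilization of a formal Lagrangian immersion of $X$. The matrix of intersection numbers of $A$ and $B$ is the identity modulo $2$, so $H^2(X,N_0;\R)=0$. By the Gromov-Lees theorem, $e$ extends to a Lagrangian immersion in this formal class.

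We have $\dim C=k+1\leq n-1$. By general position, we can assume that $e$ embeds a neighborhood of the union of the collar and $C$, and that this neighborhood meets $L$ only in $N_0$. The flow of $-Y$, cut off inside the collar, moves $X'=X_K\cap\varphi^{-1}[-c_0,4]$ into this neighborhood. After composing with this flow, $e$ embeds a neighborhood of $X'$. Extend $\Psi$ to a Weinstein chart for $e$ near $X'$, so thin that $\Psi^{-1}(L)$ is the part of $L_\varphi$ in its domain.

By Lemma~\ref{g_lm}(3), the part of \eqref{V_eq} that depends on $t$ lies over $X'$ and satisfies $|\xi\,dg_t|=O(\sqrt\delta)$. For small $\delta$, it lies in the domain of $\Psi$. Inserting it into $L\times\R$, we obtain an immersed Lagrangian cobordism $W\to M\times T^*\R$. Its formal structure is homotopic to $F$, and its only double points are those over $\Theta\times[1,\infty)$.

\emph{The positive end.} Let $\iota\colon\Lambda\to M$ be the slice $t=1$. By Lemma~\ref{g_lm}(2), its two sheets $\xi<0$ and $\xi>0$ near $\Theta$ are the graphs of $-\frac\eps2df$ and $\frac\eps2df$. After a fiberwise translation of the chart and a rescaling of $h_A$ and $h_B$, the immersion $\iota$ is modeled on $N$. The sheet $j_1$ is the one with $\xi>0$.

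We verify condition (b) of Proposition~\ref{whitney_prop}. For a bigon $\gamma$, the points of $\cV$ with $q\in\gamma$ and $t\leq1$ form an annulus in $W$ from $j_0\gamma$ to $j_1\gamma$. These two loops are contractible in $W$, and so they bound disks $E_0$ and $E_1$ in $\Lambda$. The annulus and the disks form a sphere in $W$. The annulus is mapped into the cotangent fibers over $\gamma$, with its boundary on the zero section. Hence the image of this sphere in $M$ is homotopic to $\iota E_0\cup\iota E_1$. By assumption, its class comes from $\pi_2(\Lambda)$. We can thus change $E_1$ so that it becomes trivial.

\emph{Removal of the double points.} Continue the cobordism over $1\leq t\leq2$ by the suspension of the homotopy of Proposition~\ref{whitney_prop}, and then by a cylinder. This changes neither the diffeomorphism type nor the formal class. Both ends are now embedded, and the double points form a compact set. Their preimages form two disjoint compact sets $\mathcal D_0\subset\Lambda_0\times[1,2]$ and $\mathcal D_1\subset\Lambda_1\times[1,2]$.

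Suppose $m_0$ is near $\mathcal D_0$, $m_1$ is near $\mathcal D_1$, and the two points have the same image in $M$ and the same value of $t$. Then
\begin{equation}\label{ineq_eq}
p_t(m_1)\leq p_t(m_0).
\end{equation}
For $t\geq1$, equality holds by Proposition~\ref{whitney_prop}. For $t<1$, the inequality follows from $p_t=\xi\,\partial_tg_t$ and $\partial_tg_t\leq0$.

On an immersed Weinstein neighborhood of the cobordism, choose a compactly supported Hamiltonian that vanishes near $\mathcal D_0$ and generates the negative $p_t$-translation near $\mathcal D_1$. Move the cobordism by its flow for a short positive time. By \eqref{ineq_eq}, there are no double points near the old ones. By compactness, none appear elsewhere.
\end{proof}

\section{Cancellation of double points}\label{cancel_sec}

This section proves Proposition~\ref{whitney_prop}. Lemma~\ref{twist_lm} reverses signs, so that paired points have Whitney disks in an abstract diagram. Lemma~\ref{zip_lm} extends the two sheets over these disks; this is the only step that uses the reversing sphere. Lemma~\ref{cancel_lm} then removes the critical points of $f$.

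\begin{lem}\label{twist_lm}
Suppose $\iota$ is modeled on $N$ and $\wt P$ is a twist of $N$. There is a compactly supported Hamiltonian isotopy $\psi_t$ of $M$, fixing $\iota j_0(\Theta)$ pointwise, such that $\psi_1\iota$ is modeled on $\wt P$. The restrictions of $j_0$ and $j_1$ to $\Theta$ are unchanged.
\end{lem}

\begin{proof}
Near the part $|x|\leq1$ of a twisted edge, write
$$Q(\eta)=\tfrac12\lr{G\eta,\eta},\qquad Q(R_x^{-1}\eta)=\tfrac12\lr{G_x\eta,\eta}$$
with invertible symmetric matrices $G$ and $G_x$. The matrix $S_x=G_x^{-1}-G^{-1}$ vanishes near $x=\pm1$. Let $(p_x,p)$ be the coordinates dual to $(x,\eta)$. The time-one map of the Hamiltonian $\frac12\lr{S_xp,p}$ is
$$(x,\eta,p_x,p)\longmapsto\big(x,\ \eta+S_xp,\ p_x-\tfrac12\lr{S_x'p,p},\ p\big).$$
It takes the point of the graph of $dQ$ with $p=G\eta$ and $p_x=0$ to a point with
$$\eta=G_x^{-1}p,\qquad p_x=\tfrac12\lr{G_x^{-1}G_x'G_x^{-1}p,p}=\tfrac12\lr{G_x'\eta,\eta}.$$
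By Lemma~\ref{T_lm}, the image is the graph of $d(\wt f\circ T^{-1})$.

Cut the Hamiltonian off outside a small neighborhood of the edge. It still vanishes to second order on the zero section, so its flow fixes the zero section pointwise. Do this for all twisted edges. We then replace $j_0$ by $j_0\circ T$, compose $\Phi$ with the cotangent lift of $T$, and define the new $j_1$ by \eqref{sheet_eq}.
\end{proof}

Call a diagram with a pairing \textsf{prepared} if $N$ is closed, paired points have opposite signs, and the pairs are equipped with disjoint embedded Whitney disks. Thus, each disk is bounded by a \textsf{Whitney circle}, made of an arc in $A$ and an arc in $B$ that miss the other points of $A\cap B$. The disk is normal to $A$ and $B$ along these arcs and is otherwise disjoint from $A\cup B$.

Let $\Delta$ be the union of the disks, and let $Z\subset X$ be the union of $\Theta$ and the part of $f^{-1}(0)$ lying over $\Int\Delta$. The components of $Z-\Theta$ are open $2$-disks. By Lemma~\ref{f_lm}(3), $Z$ is the intersection of the compact sets $X_K\cap\{|f|\leq\nu\}$, as $K$ shrinks to $A\cup B\cup\Delta$ and $\nu\to0$. In particular, $Z$ is compact, and so is
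$$\Sigma=\{s\,df(w):w\in Z,\ 0\leq s\leq1\}\subset T^*X.$$

\begin{lem}\label{zip_lm}
Let $\iota$ be modeled on a prepared diagram and satisfy conditions (a) and (b) of Proposition~\ref{whitney_prop}. Then $h_A$ and $h_B$ can be changed away from $A\cup B$, and $\iota$ can be composed with a compactly supported Hamiltonian diffeomorphism, so that the following holds. The germs of $j_0$ and $j_1$ along $\Theta$ extend to open embeddings of a neighborhood $U$ of $Z$ with disjoint images. The germ of $\Phi$ extends to a symplectic embedding of a neighborhood of $\Sigma$. The identities \eqref{sheet_eq} hold on $U$, and
$$\iota^{-1}(\Phi(\Sigma))=j_0(Z)\cup j_1(Z).$$
\end{lem}

\begin{proof}
\emph{Extension of the sheets.} Let $P$ be a thin neighborhood of $A\cup B$ and $U_0\subset X(P)$ be a regular neighborhood of $\Theta$ on which \eqref{sheet_eq} holds. Choose a large closed disk in each component of $Z-\Theta$, and let $D$ be their union. We can assume that $Z-\Int D\subset U_0$.

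The space $X(P)$ is homotopy equivalent to $A\cup B$ with every sphere coned off. Hence the inclusions $\Theta\subset U_0\subset X(P)$ are homotopy equivalences. A component of $\partial D$ is homotopic in $X(P)$ to its Whitney circle, and so to its bigon. It is therefore homotopic to the bigon in $U_0$. By (b), the maps $j_0$ and $j_1$ extend from $\partial D$ to $D$ so that $\iota j_0|_D$ and $\iota j_1|_D$ are homotopic, by a homotopy equal to $\Phi(s\,df)$ on $\partial D$.

Along $\partial D$, the differential of $j_0$ identifies $TX$ with $j_0^*T\Lambda$. On each component of $D$, the obstruction to extending this identification lies in $\pi_1(SO(n))=\Z/2$. Taking the connected sum of the disk with a sphere $\sigma$ changes the obstruction by $\lr{w_2(\Lambda),\sigma}$. By (a), we can make it vanish without changing the homotopy class of $\iota j_0|_D$. We do the same for $j_1$.

Since $\dim Z\leq2$ and $n\geq6$, we can assume that $j_0$ and $j_1$ embed $Z$ with disjoint images. The map $\pi_1(SO(n-2))\to\pi_1(SO(n))$ is an isomorphism, so the identifications of normal bundles extend over $D$. Thus, $j_0$ and $j_1$ extend to open embeddings of a neighborhood of $Z$ with disjoint images.

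\emph{Extension of the chart.} The map $\iota j_0$ is a Lagrangian embedding near $Z$. Extend the germ of $\Phi$ along $\Theta$ to a Weinstein chart for it. Multiplying $h_A$ and $h_B$ by the same positive function, equal to $1$ near $A\cup B$, changes neither $Z$ nor the germ of $f$ along $\Theta$. It multiplies $df|_Z$ by this function. In this way, we arrange that $\Sigma$ lies in the domain of $\Phi$.

Enlarge $D$ so that \eqref{sheet_eq} still holds near $Z-\Int D$. Then
$$J_0=\iota\circ j_1,\qquad J_1=\Phi\circ df$$
are Lagrangian embeddings of a neighborhood $D\times B^{n-2}$ of $D$ that agree near $\partial D\times B^{n-2}$. Their restrictions to $D$ are homotopic relative to $\partial D$, since both are homotopic to $\iota j_0|_D$ by homotopies equal to $\Phi(s\,df)$ on $\partial D$.

\emph{Moving the second sheet.} Since $\pi_2(U(n))=0$, the embeddings $J_0$ and $J_1$ are formally homotopic relative to $\partial D\times B^{n-2}$. By the Gromov-Lees theorem, they are joined by Lagrangian immersions $J_t$ which are independent of $t$ near this set. By general position, we can assume that each $J_t$ embeds $D$ and that $J_t(\Int D)$ misses the compact $2$-dimensional set
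$$Z'=\iota j_0(Z)\cup\iota j_1(Z-\Int D).$$
Near $D$, the family $J_t$ is a Lagrangian isotopy. Its variation is a closed $1$-form vanishing near $\partial D$. Since $H^1(D,\partial D;\R)=0$, it has a primitive vanishing there. Hence there is a Hamiltonian isotopy $\psi_t$, compactly supported in $M-Z'$, with $\psi_tJ_0=J_t$ near $D$. After replacing $\iota$ by $\psi_1\iota$, the identities \eqref{sheet_eq} hold near $Z$.

\emph{The other sheets.} The double points of $\iota$ are still those over $\Theta$. Thus, the compact set $\iota j_0(Z)\cup\iota j_1(Z)$ has preimage $j_0(Z)\cup j_1(Z)$, and near it $\iota(\Lambda)$ consists only of the two sheets \eqref{sheet_eq}. The rest of $\iota(\Lambda)\cap\Phi(\Sigma)$ is therefore a compact subset of the $3$-manifold
$$\Phi\big(\{s\,df(w):w\in Z-\Theta,\ 0<s<1\}\big).$$
Since $n+3<2n$, it is removed by a small generic Hamiltonian diffeomorphism supported near it.
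\end{proof}

\begin{lem}\label{cancel_lm}
Let $N$ be prepared and $\cO$ be a neighborhood of $\Sigma$ in $T^*X$. There are a compact set $S\subset X$ and a smooth path of functions $f_t$, $t\in[0,2]$, equal to $f$ outside $S$, such that
\begin{enumerate}
\item $f_0=f$, and $f_2$ has no critical points;
\item $df_t(S)\subset\cO$ for all $t$;
\item $\partial_tf_t$ vanishes at every critical point of $f_t$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a compact neighborhood $S$ of $Z$ and $\delta>0$ such that
$$s\,df(w)+p\in\cO\qquad\text{for all}\quad w\in S,\ \ 0\leq s\leq1+\delta,\ \ |p|\leq\delta.$$
Let $\zeta\colon\R\to\R$ be compactly supported, with $\zeta(s)=s$ for $|s|\leq1$ and $-\delta\leq\zeta'(s)<1$ for $|s|>1$. Let $\chi\colon N\to[0,1]$ equal $1$ on a neighborhood $O$ of $A\cup B\cup\Delta$. Take its support so small, and then $\nu>0$ so small, that $\chi\zeta(f/\nu)$ is supported in $\Int S$ and $\nu|\zeta(f/\nu)\,d\chi|<\delta/2$ on $S$. For $t\in[0,1]$, put
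$$f_t=f-t\nu\chi\,\zeta(f/\nu).$$
Since $Y\chi=0$,
$$df_t=\big(1-t\chi\zeta'(f/\nu)\big)df-t\nu\zeta(f/\nu)\,d\chi,\qquad Yf_t=\big(1-t\chi\zeta'(f/\nu)\big)Yf.$$
The first identity gives (2). By the second, the critical set of $f_t$ is $\Theta$ for $t<1$, and $\partial_tf_t=0$ there. The function $f_1$ vanishes on
$$\cK=\{\chi=1,\ |f|\leq\nu\},$$
which contains $\Theta$ in its interior. Moreover, $Yf_1=0$ on $\cK$ and $Yf_1>0$ on $X-\cK$.

We next change $Y$ inside $\Int\cK$. Each trajectory in $N\times\R$ meets $\{|f|<\nu\}$ in a nonempty interval. A partition of unity thus gives a section $N'\subset\{|f|<\nu\}$ of $N\times\R\to N$. After composing $\varphi$ with a diffeomorphism preserving the trajectories, we can assume that $N'$ is a level of $\varphi$.

Since $\dim N\geq5$, the Whitney trick along $\Delta$ gives an isotopy of $N$, supported in $O$, that removes all paired points of $A\cap B$; see the proof of \cite[Theorem 6.6]{Mil}. By \cite[Lemma 4.7]{Mil}, it is effected by changing $Y$ in a thin collar of $N'$ over $O$, and hence inside $\Int\cK$. The only remaining connecting trajectories are the selected edges of $\Theta$, one from $b_i$ to $a_i$ for each $i$. By \cite[Theorems 4.1 and 5.4]{Mil}, a further change in arbitrarily small neighborhoods of these edges gives a field $Y'$ and a function $G$ with $Y'G>0$ near $\cK$.

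We have $Y'=Y$ outside $\Int\cK$. Thus, $Y'f_1\geq0$ everywhere and $Y'f_1>0$ on $X-\cK$. Cut $G$ off, without changing it near $\cK$, so that it is supported in $S$. For small $\eps>0$ and $t\in(1,2]$, the function
$$f_t=f_1+(t-1)\eps G$$
satisfies $Y'f_t>0$ everywhere, and (2) holds. Finally, reparametrize the path to be stationary to infinite order at $t=0,1,2$. This makes it smooth and gives (3) at $t=1$.
\end{proof}

\begin{proof}[{\bf\emph{Proof of Proposition \ref{whitney_prop}}}]
Twist the diagram at one point of each pair whose two signs agree. By Lemma~\ref{twist_lm}, after a Hamiltonian isotopy $\iota$ is modeled on the twisted diagram $\wt P$. Conditions (a) and (b) are unaffected.

Choose disjoint Whitney circles in $\wt P$ for all pairs. This is possible because $k\geq2$ and because paired points are adjacent if $l=1$. By (b), each bigon is contractible in $\Lambda$, so each Whitney circle preserves orientation. Since paired points have opposite signs, each circle has a collar of the kind that a Whitney disk requires. The collars run to disjoint orientation-preserving circles on the boundary of a compact regular neighborhood of $A\cup B$. Attach $2$-handles along these circles with any framings, double the result, and extend $h_A$ and $h_B$ positively. The collars and the cores of the handles form Whitney disks. We obtain a prepared diagram with the same germ of $f$ along $\Theta$, and we apply Lemma~\ref{zip_lm} to it.

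All changes so far are ambient Hamiltonian isotopies. Their generating functions are pulled back from $M$, and they preserve the preimages $j_0(\Theta)$ and $j_1(\Theta)$ of the double points.

By Lemma~\ref{zip_lm}, there is a neighborhood $\cO\subset T^*U$ of $\Sigma$, contained in the domain of $\Phi$, such that
$$\iota^{-1}(\Phi(\cO))\subset j_0(U)\cup j_1(U).$$
Let $f_t$ and $S$ be as in Lemma~\ref{cancel_lm}. Define $\iota_t$ by $\iota_t\circ j_1=\Phi\circ df_t$ on $U$ and by $\iota_t=\iota$ elsewhere. This is an exact regular homotopy. Its generating function is $\partial_tf_t$ on the sheet $j_1(U)$ and zero elsewhere. The double points of $\iota_t$ are the pairs $\{j_0(w),j_1(w)\}$ with $w$ a critical point of $f_t$. By Lemma~\ref{cancel_lm}, the generating function vanishes at both points of each pair, and $\iota_2$ is an embedding. We take $\Lambda_0=j_0(S)$ and $\Lambda_1=j_1(S)$.
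\end{proof}

\section{Local systems of orientations}\label{ls_sec}

In this section, we use \eqref{hol_eq} to orient the Floer trajectories of a cobordism that has no reversing sphere. This establishes Theorem~\ref{rigid_thm}. The two corollaries are proved at the end.

Let $V$ be a connected exact Lagrangian cobordism from $L$ to $L'$ over a Liouville manifold $M$. We use its Floer theory as set up in \cite[Sections 4 and 5]{BC} and \cite[Section 2]{Sua}, with Hamiltonians that are positive multiples of $t$ near the ends of $V$. We need three standard facts, none of which involves orientations.
\begin{itemize}
\item The moduli spaces of Floer strips, of continuation strips, and of homotopies between the latter are compact up to breaking.
\item One such Hamiltonian displaces $V$ and so has no chords.
\item For a small autonomous Hamiltonian restricting to a Morse function on $V$, and suitable almost complex structures, the chords are the critical points. The rigid strips are then the gradient lines that define the Morse complex of $(V,L)$.
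\end{itemize}
With local coefficients in $\F_2[\pi]$, they give
\begin{equation}\label{mod2_eq}
H_*(V,L;\F_2[\pi])=0.
\end{equation}

A \textsf{cap} of a nondegenerate chord is a map $w$ from the disk with one boundary puncture to $M\times T^*\R$, with boundary on $V$ and asymptotic to the chord. It determines a real Cauchy-Riemann operator $D_w$. Let $o(w)$ be the infinite cyclic group whose generators are the orientations of $\det D_w$. These groups form a local system on the space of caps of the chord.

\begin{lem}\label{hol_lm}
If $V$ contains no reversing sphere, this local system has trivial holonomy.
\end{lem}

\begin{proof}
Let $w_s$ be a loop of caps. Gluing in the reverse of the fixed cap $w_0$ gives a loop of disks with boundary on $V$. By the gluing isomorphism for determinant lines, the two loops have the same holonomy. A boundary point on the fixed cap does not move, so the first term of \eqref{hol_eq} vanishes. For the same reason, the loop of disks defines an element of $\pi_3(M\times T^*\R,V)$. The torus traced by the boundary is homologous to the boundary $\sigma\in\pi_2(V)$ of this element. By \eqref{hol_eq}, the holonomy is $\lr{w_2(V),\sigma}$. Since $\sigma$ vanishes in $\pi_2(M)$, this number is zero.
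\end{proof}

\begin{proof}[{\bf\emph{Proof of Theorem \ref{rigid_thm}}}]
By Lemma~\ref{hol_lm}, the group $o(w)$ depends only on the homotopy class of $w$, up to canonical isomorphism. Let $CF$ be the direct sum of these groups over all triples consisting of a chord, a homotopy class of caps, and a lift of the initial point of the chord to the universal cover $\wt V$.

A strip $u$ transports both the cap and the lift. If $u$ is rigid, gluing of determinant lines gives an isomorphism $o(w)\to o(w\#u)$. Summing these isomorphisms defines the differential, the continuation maps, and the chain homotopies between them. Since gluing is associative, the usual identities hold. One Hamiltonian has no chords, so $CF$ is acyclic for every Hamiltonian.

For a small Hamiltonian, gradient lines carry constant caps to constant caps in both directions. The triples with constant cap thus span a direct summand of $CF$. The orientation lines and signs of this summand are those of Morse theory, up to a rank-one local system, which is trivial on $\wt V$. Hence it is the Morse complex of $\wt V$ relative to the preimage of $L$, and its homology $H_*(V,L;\Z[\pi])$ vanishes.
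\end{proof}

\begin{proof}[{\bf\emph{Proof of Corollary \ref{class_cor}}}]
The conditions are sufficient by Theorem~\ref{main_thm}. Conversely, an exact Lagrangian cobordism has a formal structure and satisfies \eqref{mod2_eq}. Its Maslov class vanishes, since that of $L$ does and $\pi_1(L)\cong\pi$.

For such cobordisms, Su\'arez \cite[Section 4]{Sua} shows that the Whitehead torsion of the Floer complex is invariant under the displacing isotopy. It follows that the torsion of $(V,L)$ is zero. She works over $\Z[\pi]$ and uses a spin structure only to define signs. Over $\F_2[\pi]$, which is the setting of Sullivan's original argument \cite{Sul}, no signs are needed, and the conclusion is $\tau_2(V,L)=0$.

An $h$-cobordism deformation retracts to $L$. It therefore admits a formal structure and satisfies all the other assumptions, which gives the last claim.
\end{proof}

\begin{proof}[{\bf\emph{Proof of Corollary \ref{dich_cor}}}]
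(1) Let $V$ be such a cobordism. It is simply connected by \cite[Theorem 1.2]{BS}. By \eqref{mod2_eq}, the group $\pi_2(V,L)\cong H_2(V,L;\Z)$ is finite of odd order. An odd multiple of a reversing sphere in $V$ would thus be a reversing sphere in $L$. Hence Theorem~\ref{rigid_thm} applies, and $V$ is a product by the $h$-cobordism theorem.

(2) Embed a simply connected $3$-complex whose only reduced homology group is $H_2=G$ in $\R^{n+1}$, and let $W_0$ be a regular neighborhood of it. The codimension is at least $4$, so the pair $(W_0,\partial W_0)$ is $3$-connected. Let $W$ be the boundary connected sum of $W_0$ with the top of $L\times[0,1]$. Its positive end $L'=L\#\partial W_0$ is simply connected, with $H_2(L')\cong H_2(L)\oplus G$, and $\pi_2(L')\to\pi_2(W)$ is onto.

Since $|G|$ is odd, $H_*(W,L;\F_2)=0$. The torsion vanishes because $K_1(\F_2)=0$. Since $W_0$ is parallelizable, collapsing it to a point gives a formal structure on $W$. The claim now follows from Theorem~\ref{main_thm}.
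\end{proof}

\begin{thebibliography}{ACGK}

\bibitem[ACGK]{ACGK} M. Abouzaid, S. Courte, S. Guillermou, T. Kragh, \emph{Twisted generating functions and the nearby Lagrangian conjecture}, Duke Math. J. 174 (2025), no. 5, 949--1011

\bibitem[AK]{AK} M. Abouzaid, T. Kragh, \emph{Simple homotopy equivalence of nearby Lagrangians}, Acta Math. 220 (2018), 207--237

\bibitem[Arn]{Arn} V. I. Arnold, \emph{Lagrange and Legendre cobordisms I, II}, Funct. Anal. Appl. 14 (1980), 167--177 and 252--260

\bibitem[Aud]{Aud} M. Audin, \emph{Quelques calculs en cobordisme lagrangien}, Ann. Inst. Fourier 35 (1985), 159--194

\bibitem[BS]{BS} J.-F. Barraud, L. S. Su\'arez, \emph{The fundamental group of a rigid Lagrangian cobordism}, arXiv:1702.02345

\bibitem[BC]{BC} P. Biran, O. Cornea, \emph{Lagrangian cobordism I}, J. Amer. Math. Soc. 26 (2013), 295--340

\bibitem[Con]{Con} C. Conley, \emph{Isolated Invariant Sets and the Morse Index}, CBMS Regional Conference Series 38, AMS, 1978

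\bibitem[DR]{DR} G. Dimitroglou Rizell, \emph{Legendrian ambient surgery and Legendrian contact homology}, J. Symplectic Geom. 14 (2016), 811--901

\bibitem[Eli]{Eli} Y. Eliashberg, \emph{Cobordisme des solutions de relations diff\'erentielles}, S\'eminaire Sud-Rhodanien de G\'eom\'etrie I, Hermann, 1984, 17--31

\bibitem[EM]{EM} Y. Eliashberg, N. Mishachev, \emph{Introduction to the $h$-Principle}, Graduate Studies in Mathematics 48, AMS, 2002

\bibitem[EMu]{EMu} Y. Eliashberg, E. Murphy, \emph{Lagrangian caps}, Geom. Funct. Anal. 23 (2013), 1483--1514

\bibitem[FOOO]{FOOO} K. Fukaya, Y.-G. Oh, H. Ohta, K. Ono, \emph{Lagrangian Intersection Floer Theory: Anomaly and Obstruction}, AMS, 2009

\bibitem[Geo]{Geo} P. Georgieva, \emph{The orientability problem in open Gromov-Witten theory}, Geom. Topol. 17 (2013), 2485--2512

\bibitem[Gro]{Gro} M. Gromov, \emph{Partial Differential Relations}, Springer, 1986

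\bibitem[Hau]{Hau} L. Haug, \emph{Lagrangian antisurgery}, Math. Res. Lett. 27 (2020), 1423--1464

\bibitem[Lee]{Lee} J. A. Lees, \emph{On the classification of Lagrange immersions}, Duke Math. J. 43 (1976), 217--224

\bibitem[Mil1]{Mil} J. Milnor, \emph{Lectures on the $h$-Cobordism Theorem}, Princeton University Press, 1965

\bibitem[Mil2]{Mil2} J. Milnor, \emph{Whitehead torsion}, Bull. Amer. Math. Soc. 72 (1966), 358--426

\bibitem[Rez]{Rez} S. Rezchikov, \emph{Floer homology via twisted loop spaces}, arXiv:1909.01325

\bibitem[Sua]{Sua} L. S. Su\'arez, \emph{Exact Lagrangian cobordism and pseudo-isotopy}, arXiv:1412.0697

\bibitem[Sul]{Sul} M. Sullivan, \emph{$K$-theoretic invariants for Floer homology}, Geom. Funct. Anal. 12 (2002), 810--872

\bibitem[Wal]{Wal} C. T. C. Wall, \emph{Geometrical connectivity I}, J. London Math. Soc. (2) 3 (1971), 597--604

\bibitem[Wei]{Wei} A. Weinstein, \emph{Contact surgery and symplectic handlebodies}, Hokkaido Math. J. 20 (1991), 241--251

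\end{thebibliography}
\end{document}
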